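# The asymptotic existence theorem for analytic systems of partial differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every formal power series solution of an analytic system of partial differential equations is the asymptotic expansion of a holomorphic solution on weighted cones. This holds for every weight outside finitely many hyperplanes and every direction in $(\mathbb C^*)^n$, with no further assumption on the system or on the series. We prove an analogous theorem, at generic points, for arbitrary singular perturbation problems. We also show that the Borel–Ritt sequence remains exact on the solutions of any coherent $\mathcal D$-module.

**Contents.** Introduction. 1. Standard operators. 2. Passive systems. 3. Levels of a linear system. 4. Relations of a formal solution. 5. Generic weights. 6. Asymptotic existence theorems. Appendix.

## Introduction

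A formal power series solution of an analytic ordinary differential equation may diverge, but in every direction it is the asymptotic expansion of a holomorphic solution on a small sector. This is the asymptotic existence theorem, due to M. Hukuhara and H. L. Turrittin for linear equations (see [Was]) and to J.-P. Ramis and Y. Sibuya [RS] in general. In several variables, R. Gérard and Y. Sibuya [GS] and H. Majima [Maj] proved theorems of this kind for integrable Pfaffian systems with poles along a normal crossing divisor. N. Honda and L. Prelli [HP1] extended Majima's expansions to multi-cones and proved a Borel–Ritt exact sequence for them. In [HP2] they allowed weighted actions.

The Borel–Ritt sequence lifts a formal series to a function. The question behind it is whether a formal *solution* lifts to a *solution*. Beyond Pfaffian systems, this is known for particular classes of equations. S. Ōuchi [Ou] and H. Yamazawa [Ya] treat Gevrey formal solutions of a single nonlinear equation, under structural conditions on that equation. M. Garay [Ga] treats linear initial value problems. Summation methods apply to various families of singular and singularly perturbed equations, see for instance [LM, Ca, Re]. As far as we know, no result covers an arbitrary system.

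We prove such a result. For $w\in\mathbb Z_{>0}^n$ and $q\in(\mathbb C^*)^n$, a *$w$-cone with direction $q$* is a set
$$\{(\tau^{w_1}q'_1,\dots,\tau^{w_n}q'_n);\ q'\in\Omega,\ 0<\tau<\tau_0\},$$
where $\Omega\Subset(\mathbb C^*)^n$ is an open neighborhood of $q$. Our main result (Theorem 6.1) is the following.

*Let $\hat u\in\mathbb C[[z_1,\dots,z_n]]^m$ be a formal solution of an analytic system of partial differential equations. For every $w$ outside a finite union of hyperplanes and every $q\in(\mathbb C^*)^n$, the system has a holomorphic solution asymptotic to $\hat u$ on a $w$-cone with direction $q$.*

The system may be nonlinear, overdetermined or underdetermined, and arbitrarily singular at the origin. The series need not be Gevrey, and small divisors are allowed. The weight may be as close as we like to a multiple of $(1,\dots,1)$. The hyperplanes cannot be omitted, and the cones cannot be replaced by polysectors (Example 6.5).

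The same method gives two further theorems. A formal solution $\sum u_k(x)t^k$ of any analytic system depending on a parameter $t$ is asymptotic to a true solution on the product of a sector and a neighborhood of a generic point $x$ (Theorem 6.2). For any coherent $\mathcal D$-module, holonomic or not, the higher Ext groups with values in flat functions vanish for generic $w$ (Theorem 6.4). In their special cases, the works quoted above give larger domains or finer estimates than we do.

The proof runs as follows. We replace the system by the ideal of all differential relations of $\hat u$. Its linearization has finitely many *levels* $0=a_0<a_1<\dots<a_e=\infty$. Between two consecutive levels $a<b$, the system can be solved for suitable derivatives, which need not be those of highest order. This lets us improve an error $\exp(-c|t|^{-a})$ to $\exp(-c|t|^{-b})$, first locally near each point of an orbit $z_i=q_it^{w_i}$. For a generic weight, gluing these local solutions amounts to solving a *finite* system of ordinary differential equations. After the last level the error is zero.

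Improving an exponentially small error along the slopes of a Newton polygon is a known method for one equation, see [Ou]. The levels are close relatives of the slopes of Y. Laurent [La], which are computed by standard bases in [ACG]. Our passive systems adapt those of C. Riquier [Ri], and Lemma 4.1 is in the spirit of B. Malgrange's generic involutivity [Mal]. The norms are variants of the majorant norms used for Goursat problems [Wag].

Section 1 contains a uniqueness result for linear systems, and Section 2 the passage from one level to the next. In Sections 3 and 4 we attach levels and passive systems to a formal solution. The exceptional weights are determined in Section 5, and the main theorems are proved in Section 6. Two estimates are left to the Appendix. We refer to [Was] for the Borel–Ritt theorem, and to [Ei] for commutative algebra and Gröbner bases.

## 1. Standard operators

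We write $x=(x_2,\dots,x_n)$ and $t=e^{-s}$, where $s$ lies in a half-strip
$$\Sigma=\{\operatorname{Re}s>s_0,\ |\operatorname{Im}s|<\eta\}.$$
We set $t^a=e^{-as}$, and $B_\rho$ denotes an open polydisc of radius $\rho$ centered at $0$. We shall increase $s_0$ and decrease $\eta,\rho$ finitely many times without notice. Estimates are for $t\to0$, uniformly in all other variables. Throughout, $0\le a<b\le\infty$.

**Definition 1.1.** A function is *moderate* if it is $O(|t|^{-N})$ for some $N$. It is *$0$-small*, or *flat*, if it is $O(|t|^N)$ for all $N$. For $0<a<\infty$, it is *$a$-small* if it is $O(\exp(-c|t|^{-a}))$ for some $c>0$. It is *$\infty$-small* if it is zero.

For holomorphic functions these properties are preserved by differentiation.

A *monomial* is a pair $\mu=(\alpha,j)\in\mathbb N^n\times\{1,\dots,m\}$. We write $\mu+\beta=(\alpha+\beta,j)$ and $\partial^\mu U=\partial^\alpha U_j$. The *degree* of $\mu$ is $|\mu|=|\alpha|+d_j$, where the shifts $d_j\in\mathbb N$ are zero unless otherwise stated. The unit vectors of $\mathbb N^n$ are $e_1,\dots,e_n$.

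A *ranking* is a total order $\prec$ on monomials given by lexicographic comparison of finitely many real functions $\omega_1=|\cdot|,\omega_2,\dots$. Each of them must be affine in $\alpha$, with linear part independent of $j$.

**Example 1.2.** We use two rankings.

1. (Reverse lexicographic) Compare $(|\mu|,-\alpha_1,\dots,-\alpha_n,j)$.
2. (Schreyer) Given a ranking and finitely many monomials $\mu_i$, give $(\beta,i)$ the degree $|\mu_i+\beta|$. Compare first the monomials $\mu_i+\beta$, then the indices $i$.

A *family* is a function $U(s;y)$ holomorphic in $y\in B_\rho\subset\mathbb C^n$. It need not be continuous in $s$, and it may depend on further parameters. Derivatives of a family are taken in $y$.

**Definition 1.3.** Let $L=\partial^\mu+\sum_\nu c_\nu\partial^\nu$ be a finite sum whose coefficients are families. We say that $L$ is *standard of type $(a,b)$ with head $\mu$* if
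$$c_\nu=\begin{cases}O(|t|^{-a(|\mu|-|\nu|)})&\text{for }\nu\prec\mu,\\ o(1)&\text{for }\nu\succeq\mu,\ |\nu|=|\mu|,\\ O(|t|^{b(|\nu|-|\mu|)})&\text{for }|\nu|>|\mu|.\end{cases}$$
For $b=\infty$ the last condition means $c_\nu=0$.

**Example 1.4.** Let $L=1+t\partial+t^3\partial^2$. Then $L$, $t^{-1}L$, $t^{-3}L$ are standard of types $(0,1)$, $(1,2)$, $(2,\infty)$, with heads $1$, $\partial$, $\partial^2$.

Let $L=(L_i)$ be finitely many standard operators of type $(a,b)$, with heads $\mu_i$. The monomials $\mu_i+\beta$ are called *principal*. The others are *parametric*, and they form a set $\Pi$. We write each principal monomial as $\mu=\mu_{i(\mu)}+\beta(\mu)$, with $i(\mu)$ minimal.

We define three operators on power series in $y$. The projection $\pi$ keeps the parametric Taylor coefficients. The projection $T_\kappa$ keeps those of degree at most $\kappa$, with $T_\infty=\mathrm{id}$. For $g=(g_i)$, the series $Eg$ is given by
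$$\pi Eg=0,\qquad \partial^\mu(Eg)(0)=\partial^{\beta(\mu)}g_{i(\mu)}(0)\quad(\mu\text{ principal}).$$

Fix an integer $p$ bounding the degrees of the monomials that occur in $L$. Let $\varrho$ be a positive function on monomials such that $\varrho(\alpha,j)=\varrho_1^{\alpha_1}\cdots\varrho_n^{\alpha_n}\varrho(0,j)$, with all $\varrho_i\le1$. For $\Lambda\ge1$ and $0<r\le1$ set
$$K=1+\Lambda r|t|^{-a},\qquad \lambda_k=\frac{\max(k-p,K)}r,\qquad \Gamma_k=\frac1{\lambda_1\cdots\lambda_k},$$
$$\|U\|=\sum_{k\ge0}\Gamma_k\max_{|\mu|=k}\varrho(\mu)|\partial^\mu U(0)|.$$
This norm depends on $s$. Since $k/(p+1)\le r\lambda_k\le\max(k,K)$, we have
$$e^{-K}r^k/k!\le\Gamma_k\le((p+1)r)^k/k!.$$
By Cauchy's inequalities, if $2(p+1)r\le\rho$, there are $C,\rho'>0$ independent of $s$ such that
$$\sup_{B_{\rho'}}|U|\le Ce^K\|U\|,\qquad \|U\|\le C\sup_{B_\rho}|U|,\qquad \|Eg\|\le C\sup_{B_\rho}|g|.\tag{1.1}$$

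The next lemma is proved in the Appendix.

**Lemma 1.5.** *One can choose $\varrho$, $\Lambda$ and $\varepsilon>0$ with the following property. For every sufficiently small $r$, and all $t$ small enough depending on $r$,*
$$\|U-\pi U-ELU\|\le\tfrac14\|U\|$$
*whenever $U=T_\kappa U$ and $\kappa\le\varepsilon r|t|^{-b}$. If $b=\infty$, this holds for all $U$ of finite norm.*

**Proposition 1.6.** *Let $Z$ be a moderate family such that $LZ$ is $b$-small. Assume that, for some $c>0$, we have $\partial^\mu Z(s;0)=0$ for all $\mu\in\Pi$ with $|\mu|\le c|t|^{-b}$ (for all $\mu\in\Pi$ if $b=\infty$). Then $Z$ is $b$-small.*

**Proof.** Take $r$ small. If $b=\infty$, then $\|Z\|$ is finite and $\|Z\|\le\|Z\|/4$, so $Z=0$.

Otherwise let $\kappa=\lfloor\min(c,\varepsilon r)|t|^{-b}\rfloor$. On $B_{\rho/2}$ we have $|Z-T_\kappa Z|\le C2^{-\kappa}\sup_{B_\rho}|Z|$, which is $b$-small. Hence $LT_\kappa Z$ is $b$-small on $B_{\rho/4}$. As $\pi T_\kappa Z=0$, Lemma 1.5 gives $\|T_\kappa Z\|\le\frac43\|ELT_\kappa Z\|$. We conclude by (1.1), since $K=o(|t|^{-b})$. $\square$

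## 2. Passive systems

On functions of $(s,x)$ we set $\partial_1=\partial/\partial s$ and $\partial_i=\partial/\partial x_i$ for $i\ge2$. We regard such a function $f$ as the family $f(s+y_1,y')$, where $y'=(y_2,\dots,y_n)$. We call $f$ *developable* if it is holomorphic and has an asymptotic expansion $\sum_{k\ge k_0}f_k(x)t^k$, with $k_0\in\mathbb Z$.

**Definition 2.1.** A *differential function* of order at most $d$ is a moderate holomorphic function $G(s,x,(u_\nu)_{|\nu|\le d})$ on a set $\{s\in\Sigma,\ x\in B_\rho,\ |u_\nu|<|t|^N\}$.

We denote the total derivatives of $G$ by $D^\beta G$. Its value on a function $u(s,x)$ is $G[u]$. For a family $U$ we set
$$G[U](s;y)=G\big(s+y_1,y',(\partial^\nu U(s;y))\big).$$
The *linearization of $G$ at $U$* is $\sum_\nu(\partial G/\partial u_\nu)[U]\,\partial^\nu$.

**Definition 2.2.** A finite system $G=(G_i)$ of differential functions is *passive of type $(a,b)$* if the following conditions hold.

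**P1.** The linearization $L_i$ of $G_i$ at $0$ has developable coefficients. It is standard of type $(a,b)$ for the reverse lexicographic ranking, with head $\mu_i$. If $b=\infty$, then $G_i$ has order at most $|\mu_i|$.

**P2.** Let $j<i$ be such that $\mu_i$ and $\mu_j$ concern the same unknown, and let $\mu_i+\beta$ be their least common multiple. Then there is an identity
$$D^\beta G_i+\sum_{\gamma,k}S_{\gamma k}D^\gamma G_k=0,\tag{2.1}$$
where the $S_{\gamma k}$ are finitely many differential functions. The operator $g\mapsto\partial^\beta g_i+\sum S_{\gamma k}[0]\partial^\gamma g_k$ is standard of type $(a,b)$ with head $(\beta,i)$, for the Schreyer ranking. If $b=\infty$, only terms with $|\mu_k+\gamma|\le|\mu_i+\beta|$ occur in (2.1).

We say that the system, or its set of heads, is *transversal* if the set
$$\Pi_0=\{\mu\in\Pi;\ \mu+ke_1\notin\Pi\text{ for some }k\}$$
is finite.

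**Example 2.3.** If no head involves $\partial_1$, then $\Pi_0=\emptyset$. If $\Pi$ is finite, so is $\Pi_0$. The single head $\partial_1$ is transversal only for $n=1$.

**Remark 2.4.** The parametric monomials of the operators in P2 are exactly the pairs $(\beta(\mu),i(\mu))$, with $\mu$ principal.

By Cauchy's inequalities, there is an $M$ with the following property. For any family $U=O(|t|^M)$, the linearizations at $U$, and the operators of P2 with coefficients $S_{\gamma k}[U]$, are still standard with the same heads. Likewise, if $u$ is flat and holomorphic, then $G[u+\cdot\,]$ is passive with the same heads.

We now take $p$ at least equal to the orders of the $G_i$, and use the norms of Lemma 1.5. The following lemma is also proved in the Appendix.

**Lemma 2.5.** *There is an $N_1$, independent of the small number $r$, with the following property. Set $\Theta=e^{2K}|t|^{-N_1}$. Let $\kappa\le\varepsilon r|t|^{-b}$, or $\kappa=\infty$ if $b=\infty$. For $t$ small, the map $\Phi(U)=EG[U]$ is holomorphic and bounded in norm by $\Theta$ on the ball $\{U=T_\kappa U,\ \|U\|<1/\Theta\}$.*

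**Proposition 2.6.** *Let $G$ be passive of type $(a,b)$ and transversal. If $G[0]$ is $a$-small, there is an $a$-small holomorphic function $u(s,x)$ such that $G[u]$ is $b$-small.*

**Proof.** There are six steps.

(i) *The limit system.* Write $L_i=\partial^{\mu_i}+\sum c_{i\nu}\partial^\nu$. For a family $U$ set $X_\nu=t^{a|\nu|}\partial^\nu U(s;0)$. Let $\mu$ be principal, $i=i(\mu)$ and $\beta=\beta(\mu)$. Leibniz's rule gives
$$t^{a|\mu|}\partial^\beta(L_iU)(s;0)=X_\mu+\sum_{\nu,\ \gamma\le\beta}\binom\beta\gamma t^{a(|\mu_i|-|\nu|+|\gamma|)}\partial^\gamma c_{i\nu}(s,0)\,X_{\nu+\beta-\gamma}.\tag{2.2}$$
By P1, each coefficient in the sum has a limit as $t\to0$, and this limit vanishes unless $\nu\prec\mu_i$.

Replace the coefficients by their limits and equate the right-hand sides to zero. This system is triangular for $\prec$. Given $W\in\mathbb C^{\Pi_0}$, it has a unique solution with $X_\mu=W_\mu$ on $\Pi_0$ and $X_\mu=0$ on $\Pi\setminus\Pi_0$. Write this solution as $X_\mu=l_\mu(W)$, and define a constant matrix $A$ by
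$$(AW)_\mu=l_{\mu+e_1}(W)\qquad(\mu\in\Pi_0).$$

(ii) *Choice of constants.* Set $\zeta=t^{-a}/a$ if $a>0$, and $\zeta=s$ if $a=0$. Thus $d\zeta/ds=t^{-a}$. Set $\varphi=e^{-\sigma\zeta}$. We choose $\sigma>0$ and $r$ so that $\sigma+A$ has no eigenvalue on the imaginary axis, and
$$G[0]=O(|\varphi|^2),\qquad \Theta^3\varphi=O(|t|^M).\tag{2.3}$$
Here $M$ is a large number depending only on $G$.

If $a>0$, we first take $\sigma$ small and generic. We then narrow $\Sigma$ so that $\operatorname{Re}\zeta\ge|\zeta|/2$, and take $r$ with $6\Lambda r<\sigma/(2a)$. In this case $\Theta^3\varphi$ is even $a$-small. If $a=0$, then $K$ is bounded and we take $\sigma$ large. In this case all the eigenvalues of $\sigma+A$ have positive real part.

(iii) *Local solutions.* For $|W|<1$, let $P$ be the polynomial in $y$ with $\partial^\mu P(0)=t^{-a|\mu|}\varphi W_\mu$ for $\mu\in\Pi_0$, and with all other Taylor coefficients zero. Since $\Gamma_k\le|t|^{ak}$, we have $\|P\|\le C|\varphi||W|$.

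If $b<\infty$, set $\tau=\varepsilon r|t|^{-b}/2$ and let $\kappa$ be an integer with $|\kappa-\tau|<1$. If $b=\infty$, let $\kappa=\infty$. On the space $\{U=T_\kappa U\}$ consider the map
$$\Psi(U)=P+U-\pi U-T_\kappa\Phi(U).$$
Its fixed points are the solutions of $\pi U=P$, $T_\kappa\Phi(U)=0$.

We have $\Phi'(0)=EL$. By Lemma 2.5, $\|\Phi'(U)-\Phi'(0)\|\le C\Theta^3\|U\|$ for $\|U\|\le1/(2\Theta)$. By Lemma 1.5 and (2.3), $\Psi$ is therefore a $\frac12$-contraction of a ball $\|U\|\le C_1|\varphi|$. Its fixed point $U^\kappa(s,W;y)$ satisfies
$$\|U^\kappa\|\le C\big(|\varphi||W|+\sup_y|G[0]|\big).\tag{2.4}$$
The map $\Psi$ does not involve the norm and is holomorphic in $(s,W)$. Hence $U^\kappa$, which is the locally uniform limit of the iterates of $0$, is holomorphic in $(s,W,y)$. By (1.1) it is $O(e^K|\varphi|)=O(|t|^M)$ on a fixed polydisc.

Set $g=G[U^\kappa]$. By (2.1) and Remark 2.4, this moderate family is killed by a system of standard operators. The equation $T_\kappa Eg=0$ says that its parametric derivatives vanish at $0$ up to degree $\kappa$. By Proposition 1.6, $G[U^\kappa]$ is $b$-small.

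(iv) *Removing $\kappa$.* We construct a holomorphic function $U(s,W;y)$ such that $\pi U=P$ and $U-U^\kappa$ is $b$-small. If $b=\infty$, take $U=U^\infty$.

Let $b<\infty$, and let $\kappa,\kappa'$ be two allowed integers. Then $G[U^\kappa]-G[U^{\kappa'}]=\widetilde L(U^\kappa-U^{\kappa'})$, where $\widetilde L$ is the mean of the linearizations along the segment joining the two families. The system $\widetilde L$ is standard and $\pi(U^\kappa-U^{\kappa'})=0$. By Proposition 1.6, $U^\kappa-U^{\kappa'}$ is $b$-small.

Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_\kappa\chi(\cdot-\kappa)=1$, and set $\widetilde U=\sum_\kappa\chi(\tau-\kappa)U^\kappa$. Then $Y=\partial\widetilde U/\partial\bar s$ is $b$-small and $\pi Y=0$. For $c>0$ small and $\Sigma$ narrow, the function
$$U(s)=\widetilde U(s)-\frac1{\pi}\int_\Sigma\exp\big(c(e^{bs'}-e^{bs})\big)\frac{Y(s')}{s-s'}\,d\operatorname{Re}s'\,d\operatorname{Im}s'$$
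has the required properties. In particular $G[U]$ is $b$-small.

(v) *An ordinary differential equation.* We look for $W(s)$ such that
$$\frac d{ds}\big(t^{-a|\mu|}\varphi W_\mu\big)=\partial^{\mu+e_1}U(s,W;0)\qquad(\mu\in\Pi_0).\tag{2.5}$$
For fixed $k$ we have $\Gamma_k\ge c_k|t|^{ak}$, so (2.4) gives $X_\nu=O(\varphi)$ for each $\nu$. By Taylor's formula and (2.3),
$$LU=G[U]-G[0]+O(|t|^{-N}e^{2K}|\varphi|^2)=o(\varphi),$$
where $N$ depends only on $G$. Induction on $\mu$ in (2.2) now gives $X_\mu=\varphi\,(l_\mu(W)+o(1))$. Thus (2.5) takes the form
$$\frac{dW}{d\zeta}=(\sigma+A)W+R(\zeta,W),$$
where $R$ is holomorphic and tends to $0$ uniformly for $|W|<1$. Its Lipschitz constant on $|W|\le1/2$ tends to $0$ as well.

Let $Q_\pm$ be the spectral projections of $\sigma+A$ for the right and left half-planes. Consider the equation
$$W(\zeta)=\int_{\zeta_0}^\zeta e^{(\sigma+A)(\zeta-\zeta')}Q_-R(\zeta',W(\zeta'))\,d\zeta'-\int_\zeta^{\zeta+\infty}e^{(\sigma+A)(\zeta-\zeta')}Q_+R(\zeta',W(\zeta'))\,d\zeta',$$
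with straight paths. If $a>0$, we work on a narrow sector $|\arg(\zeta-\zeta_0)|<\eta'$, with $\zeta_0>0$ large. This sector contains the image of a smaller half-strip. If $a=0$, then $Q_-=0$ and we work on $\Sigma$. Both kernels decay exponentially along the paths. The contraction principle gives a holomorphic solution with $|W|\le1/2$.

Set $V(s;y)=U(s,W(s);y)$. If $a>0$, then $V$ is $a$-small by (ii). If $a=0$, then $R(\zeta,0)$ is flat by (2.4), and the integral equation gives
$$\sup_{\zeta+\mathbb R_{\ge0}}|W|\le C\sup_{\zeta+\mathbb R_{\ge0}}|R(\cdot,0)|.$$
Hence $W$ is flat, and so is $V$ by (2.4).

(vi) *Gluing.* Set $Z=(\partial_s-\partial_{y_1})V$. For $\mu\in\Pi_0$ we have $\partial^\mu Z(s;0)=0$ by (2.5). For $\mu\in\Pi\setminus\Pi_0$, the monomial $\mu+e_1$ also belongs to $\Pi\setminus\Pi_0$, and the same equality follows from $\pi V=P$. Thus $\pi Z=0$.

The operator $\partial_s-\partial_{y_1}$ kills functions of $(s+y_1,y')$. So if $\widetilde L$ is the linearization at $V$, we have $\widetilde LZ=(\partial_s-\partial_{y_1})G[V]$, which is $b$-small. By Proposition 1.6, $Z$ is $b$-small.

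Finally set $u(s,x)=V(s;0,x)$. Each difference $\partial^\nu u(s,x)-\partial_y^\nu V(s;0,x)$ is a sum of derivatives of $Z$ in $s$ and $y$. Hence $G[u](s,x)-G[V](s;0,x)$ is $b$-small, and so is $G[u]$. $\square$

## 3. Levels of a linear system

Let $\mathbb F$ be a field and $\mathbb K=\mathbb F((t))$, with its valuation $v$. Let $\delta=(\delta_i)$ be finitely many commuting derivations of $\mathbb K$ with $v(\delta_if)\ge v(f)$. Let $\mathcal N\subset\mathbb K[\delta]^m$ be a left submodule, and let $\mathcal N_d$ be the space of its elements of order at most $d$. Monomials are ranked reverse lexicographically.

Fix $\lambda>0$. The *size* of a term $c\,\delta^\mu$ is $\lambda|\mu|-v(c)$. We compare terms first by size and then by their monomials. The *head* of a nonzero operator is the monomial of its largest term. If $L$ has largest term $c\,\delta^\mu$, then $\delta^\beta L$ is the sum of $c\,\delta^{\mu+\beta}$ and of smaller terms.

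Let $\Delta_d$ be the set of heads of elements of $\mathcal N_d$. The finiteness argument below is a special case of [Mac].

**Lemma 3.1.** *The coefficient projection $\mathcal N_d\to\mathbb K^{\Delta_d}$ is bijective. There is an $\ell\ge1$ such that*
$$\Delta_d=\{\mu+\beta;\ \mu\in\Delta_\ell,\ |\beta|\le d-\ell\}\qquad(d\ge\ell).$$
*It can be chosen to depend only on $m$, the number of derivations and the sequence $(\dim\mathcal N_d)$.*

**Proof.** The projection is injective by the definition of $\Delta_d$. It is bijective because operators with distinct heads are linearly independent.

We have $\Delta_d\cup(\Delta_d+e_i)\subset\Delta_{d+1}$. Hence the pairs $(\mu,d-|\mu|)$ with $\mu\in\Delta_d$ form a set of monomials in one more variable, stable under multiplication, with $\dim\mathcal N_d$ elements of degree $d$. By Dickson's lemma, any such set is finitely generated.

There are only finitely many such sets. Otherwise a diagonal argument gives a sequence of distinct ones which is eventually constant in each degree. Its limit is finitely generated, so it is contained in all late terms. By counting it is equal to them, a contradiction. Take for $\ell$ a bound for the degrees of the generators of all these sets. $\square$

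**Definition 3.2.** Let $d\le\ell$, and let $I$ be a set of monomials such that $\mathcal N_d\to\mathbb K^I$ is bijective. A preimage of a standard basis vector is called a *reduced operator* if its order is exactly $d$.

The reduced operators form a finite set, independent of $\lambda$. Sizes are affine in $\lambda$. Hence there are numbers $0=a_0<a_1<\dots<a_e=\infty$, the *levels*, such that the heads of all reduced operators are constant between two consecutive levels.

Fix consecutive levels $a<b$. Let $L_k$ be the reduced operators, each divided by the coefficient of its head $\mu_k$.

**Proposition 3.3.** *Each $\mathcal N_d$ has a basis consisting of operators $\delta^\gamma L_k$ with distinct heads. For such a basis:*

1. *The minor of the coefficients indexed by $\Delta_d$ is $\pm1$ plus an element of positive valuation.*
2. *If $L=\sum c_{\gamma k}\delta^\gamma L_k\neq0$, then for every $\lambda\in(a,b)$, no term $c_{\gamma k}\delta^{\mu_k+\gamma}$ is larger than the largest term of $L$.*

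**Proof.** Let $\mu\in\Delta_\ell$, and let $d$ be minimal with $\mu\in\Delta_d$. The element of $\mathcal N_d$ that projects to the $\mu$-th basis vector of $\mathbb K^{\Delta_d}$ has head $\mu$. By minimality it has order $d$, so it is reduced. Together with Lemma 3.1, this gives the bases.

In the minor, the entry in row $\mu$ and column $\nu$ has valuation at least $\lambda(|\nu|-|\mu|)$, and the inequality is strict if $\nu\succ\mu$. So every permutation other than the identity contributes a term of positive valuation. The diagonal entries have leading term $1$. This proves 1.

Assertion 2 holds because the heads are distinct, so the largest of these terms cannot cancel. $\square$

## 4. Relations of a formal solution

Let $\hat u\in\mathbb C[[z]]^m$ with $\hat u(0)=0$. We treat two situations together. In each of them we specify the field $\mathbb F$, the derivations $\delta_i$, and a subgroup $\mathcal U\subset\mathbb F^\times$.

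**(W) Weights.** Given $w$ and $q$, set
$$z_1=q_1t^{w_1},\qquad z_i=q_it^{w_i}e^{x_i}\quad(i\ge2).\tag{4.1}$$
This embeds $\mathbb C[[z]]$ in $\mathbb K=\mathbb F((t))$, where $\mathbb F$ is the field of meromorphic functions on $\mathbb C^{n-1}$. We take $\delta_i=\partial_i$ for $1\le i\le n$. In terms of $\theta_i=z_i\partial/\partial z_i$, we have $\delta_1=-\sum w_i\theta_i$, and $\delta_i=\theta_i$ for $i\ge2$. The group $\mathcal U$ consists of the functions $ce^{\alpha\cdot x}$ with $c\in\mathbb C^*$, $\alpha\in\mathbb Z^{n-1}$. The map (4.1) is biholomorphic on small sets $\Sigma\times B_\rho$, and their images are cofinal with the $w$-cones with direction $q$.

**(P) A parameter.** Here $z=(t,x)$ and $\hat u=\sum u_k(x)t^k$, with all $u_k$ holomorphic on one neighborhood of $0$. The field $\mathbb F$ consists of the meromorphic germs at $x=0$. We take only the derivations $\delta_i=\partial_i$ with $i\ge2$, and we set $\mathcal U=\mathbb F^\times$.

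We call a nonzero element of $\mathbb K$ *admissible* if its leading coefficient belongs to $\mathcal U$. Set
$$R_d=\mathbb C\{z,u\}[u_\mu;\ 1\le|\mu|\le d].$$
Let $\operatorname{ev}:R_d\to\mathbb C[[z]]$ be the substitution $u_\mu\mapsto\delta^\mu\hat u$. Its image lies in $\mathbb K$, and its kernel $\mathfrak p_d$ is prime. The total derivatives $D_i$ send $\mathfrak p_d$ into $\mathfrak p_{d+1}$. Let $\mathfrak m_d$ be the maximal ideal of the regular local ring $(R_d)_{\mathfrak p_d}$. For $f$ in this ring set
$$df=\sum_\mu\operatorname{ev}(\partial f/\partial u_\mu)\,\delta^\mu.$$
Then $d(D_if)=\delta_i\,df$. Let $\mathcal N_d$ be the $\mathbb K$-span of the $df$ with $f\in\mathfrak p_d$. The union $\mathcal N$ of these spaces is a submodule of $\mathbb K[\delta]^m$.

**Lemma 4.1.** *The map $f\mapsto df$ sends a minimal system of generators of $\mathfrak m_d$ to a basis of $\mathcal N_d$. Moreover $\mathcal N_d$ consists of all the elements of $\mathcal N$ of order at most $d$.*

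**Proof.** The generators are sent to a spanning set, so $\dim\mathcal N_d\le\operatorname{ht}\mathfrak p_d$. We prove equality by induction.

An irreducible analytic germ is generically smooth. So the Jacobian matrix of $\mathfrak p_0$ with respect to $(z,u)$ has rank $\operatorname{ht}\mathfrak p_0$ modulo $\mathfrak p_0$. Differentiating the identities $f(z,\hat u)=0$ shows that, after evaluation, its $z$-columns are combinations of its $u$-columns. This settles $d=0$.

Let $d>0$. The ideal $\mathfrak p_d$ induces a prime ideal in the polynomial ring in the $u_\mu$, $|\mu|=d$, over the residue field of $\mathfrak p_{d-1}$. Its height is $h=\operatorname{ht}\mathfrak p_d-\operatorname{ht}\mathfrak p_{d-1}$. By the Jacobian criterion in characteristic zero, the projection of $\mathcal N_d$ to the coefficients of order $d$ has rank $h$. Its kernel contains $\mathcal N_{d-1}$. Hence $\dim\mathcal N_d\ge\operatorname{ht}\mathfrak p_d$. Thus equality holds and the kernel is exactly $\mathcal N_{d-1}$, which proves both assertions. $\square$

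Section 3 therefore applies to $\mathcal N$. For each $d\le2\ell$, choose a column $f_d$ of elements of $\mathfrak p_d$ that generate $\mathfrak m_d$ minimally. Choose $h_d\in R_d\setminus\mathfrak p_d$ with $h_d\mathfrak p_d\subset(f_d)$, and let $J_d=(\partial f_d/\partial u_\mu)$. We consider two conditions.

**H1.** For $d\le2\ell$, the series $\operatorname{ev}h_d$ and the nonzero maximal minors of $\operatorname{ev}J_d$ are admissible.

**H2.** Between any two consecutive levels, the heads of the reduced operators are transversal.

In situation (P), we regard the heads as monomials in $n$ variables with $\alpha_1=0$. Both conditions then hold automatically.

**Proposition 4.2.** *Assume H1 and H2. Then the equations $f=0$, $f\in\mathfrak p_1$, have a holomorphic solution $u(s,x)$ with asymptotic expansion $\hat u$ on a set $\Sigma\times(x^0+B_\rho)$.*

*In situation (W) we may take $x^0=0$. In situation (P) we may take any $x^0$ near $0$ outside a hypersurface, and we may first rotate $t$ by any angle.*

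**Proof.** Let $\widetilde R_d$ be the localization of $R_d$ at the elements with admissible evaluation. By H1, $f_d$ generates $\mathfrak p_d\widetilde R_d$.

(i) *Equations.* A reduced operator of order $d$, attached to a set $I$, is the differential of a component $G_k$ of $(J_d^I)^{-1}f_d$. Here $J_d^I$ is the square submatrix with columns $I$. By H1, $G_k\in\mathfrak p_d\widetilde R_d$. By Cramer's rule, the nonzero coefficients of $dG_k$ are, up to sign, ratios of maximal minors of $\operatorname{ev}J_d$. So they are admissible.

Fix consecutive levels $a<b$, and divide $G_k$ by $\partial G_k/\partial u_{\mu_k}$, which is a unit of $\widetilde R_d$. Then $dG_k=L_k$. Note that the systems $(G_k)$ attached to different intervals differ only by units.

Let $d\le2\ell$, and let $(\delta^\gamma L_k)$ be a basis of $\mathcal N_d$ as in Proposition 3.3. Write the column $(D^\gamma G_k)$ as $Yf_d$, with $Y$ a square matrix over $\widetilde R_d$. Take differentials, and then the minors indexed by $\Delta_d$. By Proposition 3.3 and H1, $\operatorname{ev}\det Y$ is admissible. Hence
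$$\text{these }D^\gamma G_k\text{ generate }\mathfrak p_d\widetilde R_d.\tag{4.2}$$

(ii) *Identities.* Let $j<i$, and let $\mu=\mu_i+\beta=\mu_j+\beta'$ be the least common multiple of the two heads. Let $d$ be the larger of the orders of $\delta^\beta L_i$ and $\delta^{\beta'}L_j$. Then $d\le2\ell$, and (4.2) gives
$$D^\beta G_i-D^{\beta'}G_j=\sum S'_{\gamma k}D^\gamma G_k,\qquad S'_{\gamma k}\in\widetilde R_d.\tag{4.3}$$
All the terms of $\delta^\beta L_i-\delta^{\beta'}L_j$ are smaller than $\delta^\mu$. Taking differentials in (4.3) and applying Proposition 3.3, we get
$$v(\operatorname{ev}S'_{\gamma k})\ge\lambda(|\mu_k+\gamma|-|\mu|)\qquad(a<\lambda<b),\tag{4.4}$$
with strict inequality if $\mu_k+\gamma\succeq\mu$.

If $b=\infty$, each $L_k$ has order $|\mu_k|$. In that case $G_k$ has order at most $|\mu_k|$, and $|\mu_k+\gamma|\le d=|\mu|$ in (4.3).

(iii) *Solution.* The equations, the units and their inverses, the identities (4.3), and the expressions of generators of $\mathfrak p_1$ given by (4.2) involve finitely many fractions. Take $x^0$ such that all these data are defined there, and such that the leading coefficients of the evaluated denominators do not vanish at $x^0$. In situation (W) this is no restriction. In situation (P) it excludes a hypersurface near $0$, which is unchanged by a rotation of $t$. Translate $x^0$ to $0$.

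By the Borel–Ritt theorem, there is a holomorphic function $u^0$ on $\Sigma\times B_\rho$ with expansion $\hat u$. Replace each variable $u_\mu$ by $\partial^\mu u^0+u_\mu$. If $N$ is large and all $|u_\mu|<|t|^N$, the denominators are bounded below by powers of $|t|$. So each of our fractions $f$ becomes a differential function. Its value at $0$ has expansion $\operatorname{ev}f$, and its linearization has expansion $df$.

Condition P1 now follows from the definition of the heads, by letting $\lambda$ tend to $a$ or to $b$. Condition P2 follows in the same way from (4.3), (4.4) and $(\beta',j)\prec(\beta,i)$. Thus on every interval between consecutive levels, $G$ is passive up to units, and it is transversal by H2.

The function $G[0]$ is flat. Apply Proposition 2.6 successively to $(a_0,a_1),\dots,(a_{e-1},\infty)$, translating the unknown by the correction each time (Remark 2.4). We obtain a flat $u^1$ with $G[u^1]=0$. By (4.2) for $d=1$, the function $u^0+u^1$ is the required solution. $\square$

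## 5. Generic weights

We consider situation (W). We may build the rings $R_d$ with the derivations $\theta_i$ in place of the $\delta_i$, since this is only a constant linear change of the variables $u_\mu$. Then $\mathfrak p_d$, $\ell$, $f_d$ and $h_d$ can be chosen independently of $w$ and $q$.

**Proposition 5.1.** *Conditions H1 and H2 hold for all $q$, and for all $w$ outside a finite union of linear hyperplanes of $\mathbb R^n$.*

**Proof.** (i) Let $\mathcal V\subset\mathbb C[[z]]$ be the complex vector space spanned by the series $\operatorname{ev}h_d$ and the maximal minors of the $\operatorname{ev}J_d$, for $d\le2\ell$. It is finite dimensional. By the Cauchy–Binet formula, it is unchanged by constant linear changes of the $u_\mu$. So it does not depend on $w$.

Call an exponent of a series *minimal* if it is minimal in the support for the product order. The set $\Xi$ of all minimal exponents of elements of $\mathcal V$ is finite. Indeed, by Dickson's lemma the union of the supports has finitely many minimal elements. A series in which they all occur has no other minimal exponent. The remaining series lie in finitely many proper subspaces of $\mathcal V$, to which we apply induction on the dimension.

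Exclude the hyperplanes $w\cdot(\alpha-\alpha')=0$, for distinct $\alpha,\alpha'\in\Xi$. Then each nonzero element of $\mathcal V$ has a single monomial of lowest weight, so it is admissible. This gives H1.

(ii) Take $\lambda$ irrational between two consecutive levels. Terms of equal size then have equal degree and equal valuation. For $L\ne0$, keep the terms of maximal size, and replace their coefficients by their leading coefficients and the derivations by their symbols. This gives a homogeneous element $\operatorname{in}(L)\in\mathbb F[\xi]^m$, where $\xi_i$ is the symbol of $\theta_i$. It is the same whether we write $L$ in the $\delta_i$ or in the $\theta_i$.

In each degree, the elements $\operatorname{in}(L)$ with $L\in\mathcal N$ form, together with $0$, an $\mathbb F$-vector space. To see this, multiply the operators by powers of $t$ to make their sizes equal. The sum $\mathcal J$ of these spaces is a graded submodule of $\mathbb F[\xi]^m$. In either basis of derivations, its leading monomials are the heads of the elements of $\mathcal N$. By Proposition 3.3, $\mathcal J$ is thus generated by the $\operatorname{in}(L)$, where $L$ runs over the reduced operators for the basis $(\theta_i)$.

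These operators do not depend on $w$ or $q$. After multiplication by a minor, their coefficients lie in $\mathcal V$. By (i), two coefficients with the same valuation have the same exponent of lowest weight. Hence each $\operatorname{in}(L)$ is, up to a factor in $\mathbb F^\times$, a member of a fixed finite subset of $\mathbb C[\xi]^m$. It follows that
$$\mathcal J=\mathbb F\otimes_{\mathbb C}\mathcal J_0,$$
where $\mathcal J_0$ belongs to a finite list of graded submodules of $\mathbb C[\xi]^m$. This list is independent of $w$, $q$ and $\lambda$.

(iii) Set $\xi_w=\sum w_i\xi_i$. Let $\mathfrak q\ne(\xi_1,\dots,\xi_n)$ be an associated prime of one of the modules $\mathbb C[\xi]^m/\mathcal J_0$. The real vectors $w$ with $\xi_w\in\mathfrak q$ lie in a hyperplane, and we exclude these finitely many hyperplanes too.

The elements of $\mathbb C[\xi]^m/\mathcal J_0$ killed by a power of $\xi_w$ then form a module whose only possible associated prime is $(\xi_1,\dots,\xi_n)$. So this module is finite dimensional. The same holds over $\mathbb F$ for $\mathbb F[\xi]^m/\mathcal J$.

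We finish with the argument of Bayer and Stillman [BS]. Use the symbols of $\delta_1,\dots,\delta_n$ as variables. The first of them is $-\xi_w$. Let $\mu\in\Pi_0$. Some $\mu+ke_1$ is the leading monomial of a homogeneous element $g\in\mathcal J$. The ranking is reverse lexicographic, so $g=\xi_w^kg'$, where $g'$ has leading monomial $\mu$. As $\mu$ is parametric, $g'\notin\mathcal J$. The finite dimensional module above is therefore nonzero in degree $|\mu|$. This bounds $|\mu|$ and proves H2. $\square$

## 6. Asymptotic existence theorems

A holomorphic function $u$ on a $w$-cone is *asymptotic to* $\hat u=\sum\hat u_\alpha z^\alpha$ if
$$u(z)-\sum_{|\alpha|<N}\hat u_\alpha z^\alpha=O(|z|^N)\qquad\text{for all }N.$$
In the coordinates (4.1), $|z|$ lies between two positive powers of $|t|$, up to constants. So this is the same as having the expansion $\hat u$ in powers of $t$. All derivatives of $u$ have the corresponding expansions on smaller cones.

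**Theorem 6.1.** *Let $\hat u\in\mathbb C[[z]]^m$ be a formal solution of a finite system*
$$F\big(z,(\partial_z^\alpha u)_{|\alpha|\le d}\big)=0,$$
*where $F$ is holomorphic near $(0,(\partial^\alpha_z\hat u(0)))$. There is a finite union $Z\subset\mathbb R^n$ of linear hyperplanes with the following property. For every $w\in\mathbb Z_{>0}^n\setminus Z$ and every $q\in(\mathbb C^*)^n$, the system has a holomorphic solution asymptotic to $\hat u$ on a $w$-cone with direction $q$.*

**Proof.** Introduce unknowns $u^{(\alpha)}$ for $|\alpha|\le d$. Replace the system by
$$F(z,(u^{(\alpha)}))=0,\qquad \theta_iu^{(\alpha)}=z_iu^{(\alpha+e_i)}\quad(|\alpha|<d).$$
The two systems are equivalent on $(\mathbb C^*)^n$. Subtract from the unknowns the constant terms of the formal solution. The new equations then belong to $\mathfrak p_1$, and Propositions 5.1 and 4.2 give the result. $\square$

**Theorem 6.2.** *Let $\hat u=\sum_{k\ge0}u_k(x)t^k$, with the $u_k$ holomorphic and $\mathbb C^m$-valued on an open set $X$, be a formal solution of a finite system*
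$$F\big(t,x,(\partial_x^\alpha u)_{|\alpha|\le d}\big)=0.$$
*Assume that $F$ is holomorphic near the points $(0,x,(\partial^\alpha_x u_0(x)))$, $x\in X$. Then every point of $X$ has a connected neighborhood $X'$, and a holomorphic function $H\not\equiv0$ on $X'$, with the following property.*

*For every $x^0\in X'$ with $H(x^0)\ne0$ and every direction in the $t$-plane, the system has a holomorphic solution on the product of a sector around that direction and a neighborhood of $x^0$. This solution has the asymptotic expansion $\hat u$, uniformly in $x$.*

**Proof.** Make the same reduction, with the equations $\partial_iu^{(\alpha)}=u^{(\alpha+e_i)}$ for $i\ge2$. Then apply Proposition 4.2 in situation (P). $\square$

This applies in particular to any formal WKB solution $e^{\psi(x)/t}\sum u_k(x)t^k$ of a linear system with holomorphic coefficients, whatever the multiplicity of its characteristics. It suffices to conjugate the system by $e^{\psi/t}$ and multiply it by a power of $t$.

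**Corollary 6.3.** *In Theorem 6.1, assume that $F$, $\hat u$ and $q$ are real. Then there is a real $C^\infty$ function near $0\in\mathbb R^n$, with Taylor series $\hat u$, which is a real analytic solution on the real points of a $w$-cone with direction $q$.*

**Proof.** The ideals $\mathfrak p_d$ are stable under conjugation, so we may take the $f_d$ real. We also take $u^0$ real on real points. The fixed points and the Cauchy integral in the proof of Proposition 2.6 commute with conjugation. Hence the solution $u$ is real on real points.

By Borel's theorem there is a $C^\infty$ function $u^\infty$ with Taylor series $\hat u$. On a smaller cone, all the derivatives of $u-u^\infty$ are flat. Let $\chi$ be a smooth cut-off function on $\mathbb R^n\setminus\{0\}$, invariant under the weighted dilations, supported near the orbit of $q$ and equal to $1$ around it. Its derivatives are moderate, so $u^\infty+\chi\,(u-u^\infty)$ has the required properties. $\square$

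Let $\mathcal D$ be the ring of germs of holomorphic differential operators at $0\in\mathbb C^n$. Let $\mathcal A_{w,q}$ be the space of germs of holomorphic functions, on $w$-cones with direction $q$, that are asymptotic to a formal power series. We have the Borel–Ritt exact sequence of $\mathcal D$-modules
$$0\to\mathcal A^{<0}_{w,q}\to\mathcal A_{w,q}\to\mathbb C[[z]]\to0,\tag{6.1}$$
where $\mathcal A^{<0}_{w,q}$ consists of the flat germs.

**Theorem 6.4.** *Let $\mathcal M$ be a finitely generated left $\mathcal D$-module. For all $w$ outside a finite union of linear hyperplanes, and all $q\in(\mathbb C^*)^n$,*
$$\operatorname{Ext}^j_{\mathcal D}(\mathcal M,\mathcal A^{<0}_{w,q})=0\qquad(j>0).$$
*Consequently (6.1) remains exact after applying $\operatorname{Hom}_{\mathcal D}(\mathcal M,\cdot)$, and*
$$\operatorname{Ext}^j_{\mathcal D}(\mathcal M,\mathcal A_{w,q})\simeq\operatorname{Ext}^j_{\mathcal D}(\mathcal M,\mathbb C[[z]])\qquad(j>0).$$

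**Proof.** The ring $\mathcal D$ is noetherian of finite global dimension. Passing to finitely many syzygy modules, we may therefore assume $j=1$. Choose an exact sequence $\mathcal D^{m_2}\to\mathcal D^{m_1}\to\mathcal D^m\to\mathcal M\to0$, given by matrices $P'$ and $P$. Given a flat $g$ with $P'g=0$, we must find a flat $u$ with $Pu=g$.

We use the linear version of Section 4. Let $\mathfrak p_d$ now be the $\mathbb C\{z\}$-module of operators $L=\sum_{|\mu|\le d}c_\mu\theta^\mu$, with $c_\mu\in\mathbb C\{z\}$, such that $hL\in\mathcal D^{m_1}P$ for some nonzero $h\in\mathbb C\{z\}$. The $\mathbb K$-spans of these modules are the spaces $\mathcal N_d$ of a submodule $\mathcal N\subset\mathbb K[\delta]^m$.

Choose a basis $f_d$ of $\mathcal N_d$ inside $\mathfrak p_d\cap\mathcal D^{m_1}P$, and let $J_d$ be its coefficient matrix. Choose a nonzero $h_d\in\mathbb C\{z\}$ such that $h_d\mathfrak p_d$ lies in the $\mathbb C\{z\}$-span of $f_d$. Take $\ell$ at least equal to the order of $P$. These data are independent of $w$ and $q$, and the proof of Proposition 5.1 applies to them without change.

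Let $\widetilde{\mathcal O}$ be the localization of $\mathbb C\{z\}$ at the admissible series. Steps (i) and (ii) of Proposition 4.2, with coefficients in $\widetilde{\mathcal O}$, give operators $L_k=Q_kP$ and the identities (4.3) between them. As the $z_i$ are admissible, they also express the rows of $P$ through the $\delta^\gamma L_k$.

Any operator $Q$ with coefficients in $\widetilde{\mathcal O}$ and $QP=0$ kills $g$, because $hQ\in\mathcal D^{m_2}P'$ for some admissible $h$. So the differential functions $G_k[u]=Q_k(Pu-g)$ satisfy the same identities, and $Pu-g$ is a combination of their total derivatives. The functions $G_k[0]$ are flat. Step (iii), with $u^0=0$, gives a flat solution. $\square$

**Example 6.5.** We show that exceptional sets are needed. Euler's series $\mathrm E(\zeta)=\sum_{k\ge0}(-1)^kk!\,\zeta^{k+1}$ is the only formal solution of $\zeta^2\mathrm E'+\mathrm E=\zeta$, and it diverges.

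1. (Weights and polysectors) Let $g=\prod(z_1+\omega z_2+\omega'z_3)$, where $\omega$ and $\omega'$ run over the twelfth roots of unity. The series $\mathrm E(g)$ solves the integrable system
$$g^2\,du=(g-u)\,dg.$$
Near a smooth point of $\{g=0\}$, a holomorphic solution would be a function of $g$ satisfying Euler's equation, which is impossible. So the conclusion of Theorem 6.1 fails for $w=(1,1,1)$ and $g(q)=0$.

   Moreover there is no solution on any polysector. Indeed, given a point of a polysector, we can choose $\omega,\omega'$ so that $0$ is interior to the convex hull of $z_1,\omega z_2,\omega'z_3$. The corresponding plane then meets the polysector in a nonempty open subset of that plane.

2. (Turning points) The series $\mathrm E(tx)$ has entire coefficients in $x$ and solves $tx^2\partial_xu+u=tx$. For $t\ne0$ this equation has no holomorphic solution near $x=0$. So the function $H$ is needed in Theorem 6.2.

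**Remark 6.6.** We do not know whether, for an exceptional weight, Theorem 6.1 still holds for generic $q$. Nor do we know whether Theorem 6.2 extends to all systems involving $\partial_t$. In both cases the obstacle is transversality: if $\Pi_0$ is infinite, then (2.5) has infinitely many unknowns.

## Appendix. Proofs of Lemmas 1.5 and 2.5

For a scalar power series $f$ in $y$, set
$$f_k=\max_{|\alpha|=k}\varrho_1^{\alpha_1}\cdots\varrho_n^{\alpha_n}|\partial^\alpha f(0)|,\qquad |f|_d=\sum_{k\ge0}\Gamma_{k+d}f_k.$$
By the definition of $E$,
$$\|Eg\|\le\sum_i\varrho(\mu_i)\,|g_i|_{|\mu_i|}.\tag{A.1}$$

Leibniz's rule gives $(cf)_k\le\sum_j\binom kjc_jf_{k-j}$. Since $r\lambda_k\ge k/(p+1)$, we also have
$$\Gamma_{k+j+d}/\Gamma_{k+d}\le((p+1)r)^j\,k!/(k+j)!.$$
Hence, if $2(p+1)r\le\rho$,
$$|cf|_d\le\Big(\sum_jc_j\frac{((p+1)r)^j}{j!}\Big)|f|_d\le2\sup_{B_\rho}|c|\;|f|_d.\tag{A.2}$$

We always have $\lambda_k\ge\Lambda|t|^{-a}$. If $b<\infty$, $k\le\kappa\le\varepsilon r|t|^{-b}$ and $t$ is small, we also have $\lambda_k\le\varepsilon|t|^{-b}$. Comparing $\Gamma_{k+d}$ with $\Gamma_{k+|\nu|}$, we get for $U=T_\kappa U$
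$$\varrho(\nu)\,|\partial^\nu U|_d\le\|U\|\cdot\begin{cases}(\Lambda|t|^{-a})^{|\nu|-d}&\text{if }|\nu|\le d,\\(\varepsilon|t|^{-b})^{|\nu|-d}&\text{if }|\nu|>d\text{ and }b<\infty.\end{cases}\tag{A.3}$$

**Proof of Lemma 1.5.** Write $L_i=\partial^{\mu_i}+\sum c_{i\nu}\partial^\nu$. Since $U=\pi U+E(\partial^{\mu_i}U)_i$, we have
$$U-\pi U-ELU=-E\Big(\sum_\nu c_{i\nu}\partial^\nu U\Big)_i.$$
By (A.1)–(A.3), the pair $(i,\nu)$ contributes at most $C\,\frac{\varrho(\mu_i)}{\varrho(\nu)}\,\vartheta\,\|U\|$. Here $C$ depends only on $L$, and
$$\vartheta=\begin{cases}1&\text{if }|\nu|=|\mu_i|,\ \nu\prec\mu_i,\\ o(1)&\text{if }|\nu|=|\mu_i|,\ \nu\succeq\mu_i,\\ \Lambda^{-1}&\text{if }|\nu|<|\mu_i|,\\ \varepsilon&\text{if }|\nu|>|\mu_i|\ \ (\text{with }\varepsilon\le1).\end{cases}$$
The last case does not occur for $b=\infty$.

Let $\omega_1,\dots,\omega_h$ define the ranking, and set $\varrho(\mu)=\exp\big(-\sum_kN^{h+1-k}\omega_k(\mu)\big)$. For $N$ large we have $\varrho_i\le1$. For fixed $\nu\prec\mu$, the ratio $\varrho(\mu)/\varrho(\nu)$ tends to $0$ as $N\to\infty$. We choose $N$ so that the contributions of the first kind sum to less than $\|U\|/8$. We then choose $\Lambda$ large, $\varepsilon$ small and finally $t$ small, so that the others also sum to less than $\|U\|/8$. $\square$

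**Proof of Lemma 2.5.** Fix $i$, and let $d=|\mu_i|\le p$. The norm
$$[f]=\sum_k(1+k)^{p-d}f_k\,r^k/k!$$
is submultiplicative and defines a Banach algebra.

If $K$ is replaced by $1$, then $\Gamma_{k+d}$ becomes $r^{k+d}/\max(k+d-p,0)!$. This is comparable to $(1+k)^{p-d}r^k/k!$. Restoring $K$ multiplies it by a factor between $K^{-p}e^{-K}$ and $1$. Hence
$$C^{-1}e^{-2K}[f]\le|f|_d\le C[f],\tag{A.4}$$
where $C$ depends on $r$ but not on $s$.

By (A.3) and (A.4), for every variable $u_\nu$ of $G_i$,
$$[\partial^\nu U]\le Ce^{2K}|t|^{-N_0}\|U\|.$$
Here $N_0=bp$ if $b<\infty$. If $b=\infty$, then $|\nu|\le d$ by P1, and we take $N_0=0$.

The function $G_i(s+y_1,y',(u_\nu))$ is holomorphic and $O(|t|^{-N})$ on a polydisc $|y_j|<\rho$, $|u_\nu|<|t|^N$, for some $N$. For $r$ small we have $[y_j]\le\rho/2$. If also $[\partial^\nu U]\le|t|^N/2$, the Taylor series of this function converges normally in the Banach algebra after the substitution $u_\nu=\partial^\nu U$. Its sum $G_i[U]$ is holomorphic in $U$ and has norm $O(|t|^{-N})$. By (A.4) and (A.1), the lemma holds with $N_1=N+N_0+1$. $\square$
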